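\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{rmkks}[pro]{Remarks}
\numberwithin{equation}{section}

\newcommand{\s}{\Sigma}
\newcommand{\del}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gr}{\mathrm{gr}_t}

\title{The growth rate of the tunnel number is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57K10, 57K30, 03D35}
\keywords{Knots, Heegaard splittings, tunnel number, connected sum, Wang tiles}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether the growth rate of the tunnel number of a given knot in $S^3$ is an integer. Hence this invariant, which Kobayashi and Rieck calculated for m-small knots, cannot be calculated exactly for all knots. We also find a knot $K$ for which the successive differences of the Heegaard genera of $E(K)$, $E(K\#K)$, $E(K\#K\#K),\dots$ are not eventually periodic.
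\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an oriented knot in $S^3$, $E(K)$ its exterior, and $nK$ the connected sum of $n$ copies of $K$. The tunnel number of $K$ is $t(K)=g(E(K))-1$, where $g$ is the Heegaard genus. Any two knots satisfy $g(E(K\#K'))\le g(E(K))+g(E(K'))$. The inequality can be strict by an arbitrarily large amount \cite{Mo95,Ko}, although there are general lower bounds \cite{SS,Schirmer}. This paper concerns the problem of predicting from the summands how much genus is lost. The asymptotic loss is measured by the following invariant.

\begin{dfn}[\cite{KRgrowth}]
The {\it growth rate of the tunnel number} of $K$ is
$$\gr(K)=\limsup_{n\to\infty}\frac{t(nK)-n\,t(K)}{n-1}.$$
\end{dfn}

\noindent Since $t(nK)+1$ is subadditive in $n$, we have
\begin{equation}\label{eq:fekete}
\gr(K)+t(K)=\lim_{n\to\infty}\frac{t(nK)}{n}=\inf_n\frac{t(nK)+1}{n}.
\end{equation}

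A knot is {\it m-small} if its exterior has no essential surface with non-empty meridional boundary. For such knots the problem has good answers. Extending work of Morimoto \cite{Mo00}, Kobayashi and Rieck \cite{KRsmall} showed that genus is lost in a sum of m-small knots exactly when a proper subsum has a primitive meridian. They went on to express the growth rate of an m-small knot in terms of its bridge indices \cite{KRformula}. For example, when $t(K)=1$ it equals $\min\{1-1/b_1,\,1-2/b_0\}$, where $b_0$ and $b_1$ are the bridge indices of genus $0$ and $1$. This formula yields infinitely many different growth rates \cite{BKR}. For general knots the criterion conjectured by Morimoto is false \cite{KRconj,LQ}, and one would like to know what replaces these results. We prove that no effective formula for the growth rate exists:

\begin{thm}\label{thm:main}
There is no algorithm that, given a diagram of a knot $K\subset S^3$, decides whether $\gr(K)$ is an integer.
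\end{thm}

The reason is that finding an efficient Heegaard surface for a connected sum is a tiling problem. A {\it Wang tile} is a unit square with colored sides. A tiling by a finite set $\T$ of Wang tiles uses translates of these tiles, placed at points of $\Z^2$ so that adjacent sides have equal colors. The set $\T$ is {\it aperiodic} if it tiles the plane, but no such tiling is invariant under a non-zero translation. Berger \cite{Berger} proved that it is undecidable whether $\T$ tiles the plane, and that aperiodic sets exist. Theorem~\ref{thm:main} follows from:

\begin{thm}\label{thm:tiles}
From a finite non-empty set $\T$ of Wang tiles one can compute a knot $K\subset S^3$ and positive integers $c$, $L$ such that $t(nK)\ge cn$ for all $n$, and the following hold.
\begin{enumerate}
\item If $\T$ tiles an $N\times N$ square, then $t(N^2K)+1\le cN^2+LN$.
\item If $\T$ does not tile the plane, then there is $\epsilon>0$ such that $t(nK)\ge(c+\epsilon)n$ for all $n$.
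\item If $\T$ is aperiodic, then $t(nK)-cn\to\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:aperiodic}
There are a knot $K\subset S^3$ and an integer $c$ such that $t(nK)-cn$ tends to infinity and is $O(\sqrt n)$. In particular, the sequence $t((n+1)K)-t(nK)$ is not eventually periodic.
\end{cor}

\begin{rmkks}
\begin{enumerate}
\item The knots of Theorem~\ref{thm:tiles} are composite. We do not know whether Theorem~\ref{thm:main} holds for prime knots, or whether a growth rate can be irrational.
\item Several ingredients come from earlier work. Lowering the genus by gluing primitive annuli to the annuli of a free tangle is the mechanism of \cite{Mo95,Ko}. Counting annuli in compression bodies is the method of Scharlemann and Schultens \cite{SS}, developed further by Schirmer \cite{Schirmer}. Our smallest building block, a 2-bridge knot exterior with a tunnel removed, was used by Li \cite{Li}. Section~\ref{sec:barrier} adapts the distance arguments of \cite{Ha,BS,ScTo}, in the form given by Johnson \cite{Jo}.
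\end{enumerate}
\end{rmkks}

Here is an outline of the proof. To a cyclic word $\omega$ in two letters, called source and sink, we associate a knot $K_\omega$. A planar surface $\s$ cuts $E(K_\omega)$ into two handlebodies and cuts its boundary into annuli, one for each letter. The sinks are the annuli that are primitive in these handlebodies. Our first tool, the Barrier Theorem (Theorem~\ref{thm:barrier}), says that a sweepout of $E(K_\omega)$ by surfaces no more complicated than $\s$ must pass through $\s$.

The exterior of a connected sum consists of the exteriors of the summands and a piece $P\times S^1$, with $P$ planar. Copies of $\s$ can therefore be joined along the edges of a planar graph. The result is a Heegaard surface provided, roughly, that no face of the graph contains two sources. Our second tool, the Planar Diagram Theorem (Theorem~\ref{thm:planar}), is a converse. It extracts such a graph from a minimal genus splitting, with a number of defects at most proportional to the excess genus. We choose the words so that every vertex needs six neighbors. By Euler's formula, a graph with few defects then looks like the triangular lattice almost everywhere, and the words impose the matching rules of $\T$ on this lattice.

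\section{Background}\label{sec:background}

All manifolds are orientable. A properly embedded surface $S$ in a knot exterior is {\it meridional} if $\del S$ is a possibly empty union of meridians. Each component of $S$ separates, and none is a disk. We write $\|S\|$ for the sum of $\max\{0,-\chi\}$ over the components. Compressing a component with $\chi<0$ along an essential curve strictly lowers $\|S\|$.

Let $X$ be the exterior of a non-trivial knot $K$. Untelescoping a minimal genus Heegaard splitting \cite{ST} (see also \cite[Section 2]{Li}) gives closed surfaces
$$F_0=\emptyset,\ H_1,\ F_1,\ \dots,\ H_q,\ F_q=\del X,$$
without sphere components, which we call {\it levels}. The $H_j$ are {\it thick} and the $F_j$ are {\it thin}. They cut $X$ into $C_1^-,C_1^+,\dots,C_q^-,C_q^+$, listed from bottom to top. Each $C_j^\pm$ is a disjoint union of compression bodies, with $\del_+C_j^\pm=H_j$, $\del_-C_j^-=F_{j-1}$ and $\del_-C_j^+=F_j$. The thin levels are incompressible. In each component of $C_j^-\cup C_j^+$, either both compression bodies are trivial, or both are non-trivial and the splitting is strongly irreducible. Moreover,
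\begin{equation}\label{eq:net}
2t(K)=\sum_j\|H_j\|-\sum_j\|F_j\|.
\end{equation}

An incompressible annulus in a compression body $C$ is {\it spanning} if it joins $\del_-C$ to $\del_+C$, and {\it dipping} if its boundary lies in $\del_+C$. Let $\mathcal A\subset C$ be a disjoint union of such annuli and of disks with boundary in $\del_+C$. The components of $C$ cut along $\mathcal A$ are called {\it pieces}. For a piece $Z$ put $R_Z=Z\cap\del_-C$ and $Q_Z=Z\cap\del_+C$.

\begin{lem}\label{lem:annuli}
\begin{enumerate}
\item Each piece $Z$ is obtained by attaching 1-handles to $R_Z\times[0,1]$ along $R_Z\times\{1\}$, or to a ball if $R_Z=\emptyset$. Here $\del R_Z\times[0,1]$ consists of the spanning annuli.
\item The dipping annuli can be numbered $A_1,\dots,A_r$ so that there are disjoint disks $D_1,\dots,D_r$, each properly embedded in a piece, with the following property. The disk $D_k$ meets $A_k$ in a single essential arc, and misses $\del_-C$, the spanning annuli, and $A_1,\dots,A_{k-1}$.
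\item Suppose that $\mathcal A$ has no disks. Let $a(Z)$ be the number of disks $D_k$ in $Z$, and $\Delta(Z)=\chi(R_Z)-\chi(Q_Z)$. Then $\Delta(Z)$ is even and
$$a(Z)+|R_Z|\le1+\Delta(Z)/2.$$
\end{enumerate}
\end{lem}

\begin{proof}
For $r=0$, (1) is standard. Suppose $r>0$, and take a complete system of meridian disks that meets $\mathcal A$ minimally. If the intersection is non-empty, an outermost disk is a boundary compressing disk for a dipping annulus. If it is empty, the dipping annuli are boundary parallel, and an innermost one has a boundary compressing disk. In both cases the disk can be taken to miss the rest of $\mathcal A$. Call the annulus $A_r$ and the disk $D_r$, and replace $A_r$ by the result of the boundary compression. Up to homeomorphism, the only effect on the pieces is that one of them is cut along $D_r$. Now (1) and (2) follow by induction.

For (3), note that $2\chi(Z)=\chi(R_Z)+\chi(Q_Z)$. The intersection matrix of the disks $D_k$ in $Z$ with the cores of the corresponding $A_k$ is unitriangular, so cutting along these disks leaves $Z$ connected. By (1) the result has Euler characteristic at most $\chi(R_Z)-|R_Z|+1$. This gives the inequality.
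\end{proof}

\section{Word knots}\label{sec:knots}

\begin{dfn}
A {\it marked word} is a cyclic word $\omega$ of length $2b\ge20$ in the letters $0$ and $1$, together with a map $\delta$ as follows. The positions carrying $0$ are {\it sinks}, and those carrying $1$ are {\it sources}. There are at least two sinks in even positions and two in odd positions. The map $\delta$ assigns to each source a sink of the same parity.
\end{dfn}

Put $r(x,g)=xgxg^{-1}x^{-1}g^{-1}$, the relator of the trefoil group.

\begin{lem}\label{lem:rigid}
Let the free group $G=\langle x,g\rangle$ act on a tree without inversions. Suppose that $y=r(x,g)$ fixes a vertex, and that each edge stabilizer is trivial or conjugate to $\langle x\rangle$ or $\langle y\rangle$. Then $G$ fixes a vertex.
\end{lem}

\begin{proof}
Otherwise, pass to the minimal subtree and collapse all orbits of edges but one. We get a non-trivial splitting of $G$ over $1$, $\langle x\rangle$ or $\langle y\rangle$ in which $y$ is elliptic. In an amalgam over an infinite cyclic group the ranks of the factors add up to $3$. So one factor is cyclic and $x$ or $y$ is a proper power, which is false. An HNN extension over $\langle x\rangle$ is impossible because the elliptic elements $x$ and $y$ generate $H_1(G)$. A free splitting, or an HNN extension over $\langle y\rangle$, would make $\Z$ a free factor of the trefoil group. That group is non-cyclic and has non-trivial center, a contradiction.
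\end{proof}

\begin{pro}\label{pro:knots}
From a marked word $\omega$ of length $2b$ one can compute an oriented knot $K_\omega$ whose exterior $X$ contains a meridional sphere with $2b$ holes, $\s$, with the following properties.
\begin{enumerate}
\item $\s$ cuts $X$ into handlebodies $V$ and $W$. It cuts $\del X$ into annuli, called {\em ports}, which correspond in cyclic order to the positions of $\omega$. The even ports lie in $V$ and the odd ports in $W$.
\item $\pi_1(V)$ has a basis consisting of an element $x$ for each even sink $x$, and an element $g_y$ for each even source $y$. The core of the port $x$ represents $x$, and the core of the port $y$ represents $r(\delta(y),g_y)$. The same holds for $W$ and the odd positions.
\item Call an essential non-peripheral curve in $\s$ a {\em $V$-curve} or {\em $W$-curve} if it bounds a disk in $V$ or $W$ respectively. Both kinds exist, and any $V$-curve and $W$-curve are at distance at least $20b$ in the curve graph of $\s$.
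\end{enumerate}
\end{pro}

\begin{proof}
Let $U$ be the exterior of the two lower bridges of a 2-bridge trefoil. Its group is free on their meridians $x,g$. The boundary of the disk separating the upper bridges is a curve in $\del U$ that misses these meridians and represents $r(x,g)$. Attaching 2-handles along this curve and $x$ turns $U$ into a ball. So $U$ is the exterior of a two-string tangle, with meridians $x$ and $r(x,g)$.

For a sink $x$ with $\delta^{-1}(x)=\{y_1,\dots,y_k\}$, join $k$ copies of this tangle end to end along the strings with meridian $x$. If $k=0$, take a trivial one-string tangle. We call the result the {\it block} of $x$, and label its strings $x,y_1,\dots,y_k$. Its exterior is a handlebody with basis $x,g_{y_1},\dots,g_{y_k}$. The punctured sphere bounding a block is incompressible in the exterior of the block. Indeed, a compressing disk would separate $x$ from some $y_l$, contrary to Lemma~\ref{lem:rigid} for $\langle x,g_{y_l}\rangle$.

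Johnson and Moriah \cite[Theorem 1.2]{JM} proved that if a $2b$-plat with $b\ge3$ has height $h$ and at least three half twists in every twist region, then its bridge sphere has distance $\lceil h/(2(b-2))\rceil$. Take $h=40b^2$. Label the lower bridges by the even positions and the upper bridges by the odd positions, so that the labels of each block are consecutive. By using three or four half twists in each region we can realize any permutation of the strands. So we can make the plat a knot that visits the labels in the order of $\omega$.

Enclose the bridges belonging to each block in a ball that meets the bridge sphere in a disk, with the balls on each side disjoint. Replace the trivial tangle in each ball by the block, keeping the endpoints of each label. This defines $K_\omega$ and $\s$, and (1) and (2) hold. The disks between the blocks provide $V$-curves and $W$-curves. By the incompressibility just proved, the boundaries of the lower disks normally generate the kernel of $\pi_1(\s)\to\pi_1(V)$. Hence, by Dehn's Lemma, every $V$-curve also bounds a disk below the bridge sphere of the plat. The same argument applies to $W$, and (3) follows.
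\end{proof}

By (2), the cores of the ports of $V$ form a basis of $H_1(V)$, and likewise for $W$. Let $X^\circ$ be $X$ with a collar of $\del X$ removed, and let $\s^\circ=\s\cap X^\circ$. We say that a connected meridional surface $S$ {\it contains} $\s$ if $S\cap X^\circ=\s^\circ$ after an isotopy.

\begin{lem}\label{lem:push}
\begin{enumerate}
\item An annulus properly embedded in $V$ or $W$, whose boundary consists of cores of ports, is parallel into a port.
\item An incompressible meridional annulus or torus that misses $\s^\circ$ can be isotoped off $X^\circ$. A connected meridional surface that is the union of $\s^\circ$ and annuli contains $\s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By homology both boundary curves lie in one port. Together with part of that port, the annulus forms a torus in a handlebody. This torus does not lie in a ball, so it bounds a solid torus. The core of the port is not a proper power, so it is a longitude of the solid torus.

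(2) Remove the trivial curves in which the annuli or the torus meet $\del X^\circ$. Then use (1) to push their parts in $X^\circ$ out of $X^\circ$, innermost first.
\end{proof}

\section{The Barrier Theorem}\label{sec:barrier}

We keep the notation of Proposition~\ref{pro:knots}, and foliate $\del X$ by meridians. A {\it sweepout} of $X$ is a Morse function $f\colon X\to\mathbb R$ that is constant on each of these meridians and induces a Morse function on the circle of meridians. Its regular level surfaces are meridional.

\begin{thm}[The Barrier Theorem]\label{thm:barrier}
Let $f$ be a sweepout of $E(K_\omega)$. Suppose that every regular level surface $S$ has $\|S\|\le2b-2$ and has at most five components with $\chi\ge0$. Then some component of a regular level surface contains $\s$.
\end{thm}

We use product neighborhoods $\s\times[0,1]$ of surfaces isotopic to $\s$. We write $\s_s=\s\times\{s\}$, with $\s_0$ facing $V$. Boundaries of surfaces are unions of leaves of the foliation. A curve in $\s_s$ is called {\it essential} if it is neither trivial nor peripheral.

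\begin{lem}\label{lem:distance}
Let $S$ be a meridional surface in general position with respect to $\s\times[0,1]$, with $\|S\|\le4b$ and with at most ten components having $\chi\ge0$. Suppose that $S$ misses a $V$-curve in $\s_0$ and a $W$-curve in $\s_1$. Then some $\s_s$ is transverse to $S$ and meets it in no essential curve.
\end{lem}

\begin{proof}
Suppose not. Choose regular values $0=s_0<\dots<s_u=1$ with at most one tangency or boundary circle of $S$ between consecutive ones. Let $\mathcal C_k$ be the non-empty set of essential curves of $S\cap\s_{s_k}$. The curves of $\mathcal C_k\cup\mathcal C_{k+1}$ are disjoint in $\s$ up to isotopy. Let $i$ be the last index for which $\mathcal C_i$ can be isotoped off a $V$-curve. Let $j\ge i$ be the first index for which $\mathcal C_j$ can be isotoped off a $W$-curve. Then $j>i+2$ by Proposition~\ref{pro:knots}(3).

For $i<k<j$, no curve of $\mathcal C_k$ bounds a disk in $S$, since an innermost such curve would be a $V$-curve or a $W$-curve. So these curves fall into at most $3\|S\|+10\le12b+10$ parallelism classes in $S$.

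Suppose that two of them, $\alpha$ and $\beta$, cobound an annulus $A\subset S$. A curve of $A\cap(\s_{s_{i+1}}\cup\s_{s_{j-1}})$ that is trivial in $A$ is trivial in $\s$. Follow $A$ from $\alpha$ until reaching either $\beta$ or one of these intersection curves that is essential in $A$. Replacing disks of $A$ by disks in the two copies of $\s$, we obtain a homotopy in $\s\times[0,1]$. Hence $\alpha$ is isotopic in $\s$ to $\beta$ or to a curve of $\mathcal C_{i+1}\cup\mathcal C_{j-1}$.

Thus $\mathcal C_{i+1}\cup\dots\cup\mathcal C_{j-1}$ spans a connected subgraph of the curve graph with at most $12b+10$ vertices outside $\mathcal C_{i+1}\cup\mathcal C_{j-1}$. This gives a path of length at most $12b+17<20b$ from a $V$-curve to a $W$-curve, a contradiction.
\end{proof}

By shrinking a disk in $V$, we can choose the product so that $\s_0$ has a $V$-curve inside any given small ball in the interior of $X$. We can do this for several parallel disks at once, and simultaneously for $\s_1$ and $W$.

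\begin{cor}\label{cor:simple}
Every incompressible meridional annulus or torus in $X$ is boundary parallel.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:distance} it misses a spine of some $\s_s$, so it misses $\s^\circ$ after an isotopy. By Lemma~\ref{lem:push} it can be isotoped into a collar of $\del X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Choose the product so that $\s_0$ has two $V$-curves whose images under $f$ are disjoint, and $\s_1$ has two such $W$-curves. Near $\del X$ take it thin and transverse to the level surfaces, so that no $f|_{\s_s}$ has critical points there. After a perturbation, $f|_{\s_s}$ is a generic path of functions. In particular each level set of each $f|_{\s_s}$ has at most two critical points.

Say that $\s_s$ is {\it above} $a\in\mathbb R$ if it has a spine on which $f>a$, and define {\it below} similarly. The values that some $\s_s$ is above form an open ray, as do the values that some $\s_s$ is below.

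\smallskip\noindent{\bf Case 1. The rays are disjoint.} Take $a$ in neither ray. Each set $\s_s\cap f^{-1}(a)$ has a neighborhood in $\s_s$ whose components have first Betti number at most $3$. Such a neighborhood contains no spine. By compactness, if $a'<a<a''$ are close to $a$, then no $\s_s$ has a spine in $f^{-1}([a',a''])$. So $S=f^{-1}(\{a',a''\})$ meets every spine of every $\s_s$. Hence $S\cap\s_s$ includes an essential curve whenever it is transverse. Also $S$ misses one of our two $V$-curves and one of our two $W$-curves. For generic $a',a''$ this contradicts Lemma~\ref{lem:distance}.

\smallskip\noindent{\bf Case 2. The rays meet.} Then there are generic $a,s,s'$ with $\s_s$ above $a$ and $\s_{s'}$ below $a$. Two spines of $\s$ always meet, so $s\ne s'$. Some component $S$ of $f^{-1}(a)$ separates the two spines, and all curves of $S\cap(\s_s\cup\s_{s'})$ are trivial or peripheral.

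Compress $S$ along innermost disks of $\s_s\cup\s_{s'}$ to remove the trivial curves. Then compress as much as possible in the product between these two surfaces. After each compression keep only a component that separates the spines. The result $S'$ meets the product in an incompressible surface with peripheral boundary. By \cite[Proposition 3.1]{Wa}, each component of this surface is a boundary parallel annulus or is parallel to $\s_s$. One of them must be parallel to $\s_s$, since $S'$ separates the spines.

Hence $2b-2\le\|S'\|\le\|S\|\le2b-2$. Therefore every compression was along a trivial curve, $S$ is isotopic to $S'$, and $S'$ is the union of a copy of $\s^\circ$ and annuli. By Lemma~\ref{lem:push}, $S$ contains $\s$.
\end{proof}

\section{The Planar Diagram Theorem}\label{sec:planar}

We consider finite graphs in $S^2$, possibly disconnected and with loops and multiple edges. Vertices are drawn as small disks. A {\it corner} is an arc of the boundary of a vertex between consecutive ends of edges. A {\it face} is a boundary component of a regular neighborhood of the graph, viewed as a cyclic sequence of corners. A {\it diagram} is such a graph in which each corner is labeled as a source or a sink.

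\begin{thm}[The Planar Diagram Theorem]\label{thm:planar}
Let $\omega_1,\dots,\omega_p$ $(p\ge2)$ be marked words of lengths $2b_i\le2b$, and put
$$e=2t(\#_{i=1}^pK_{\omega_i})-\sum_{i=1}^p(2b_i-2).$$
Then $e\ge0$. Moreover there is a diagram with vertices $v_1,\dots,v_p$, each called {\em tame} or {\em wild}, and with each face called {\em regular} or {\em irregular}, such that:
\begin{enumerate}
\item At most $e$ vertices are wild, and they have at most $4be$ sinks in total.
\item The corners of a tame vertex $v_i$, read counterclockwise, are the positions of $\omega_i$.
\item The irregular faces contain at most $4be$ sources in total.
\item A regular face contains at most one source. If it contains a source $y$ of a tame vertex, then it does not contain the sink $\delta(y)$ of that vertex.
\end{enumerate}
\end{thm}

\begin{proof}
Write the exterior of the sum as $X=Y\cup X_1\cup\dots\cup X_p$. Here $X_i\cong E(K_{\omega_i})$ and $Y=P\times S^1$, where $P$ is a disk with $p$ holes and the circle fibers are meridians. We orient $P$ so that each knot runs counterclockwise around its hole. Let $T_i=\del X_i$ and $T=\bigcup T_i$. Take levels as in Section~\ref{sec:background}.

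\smallskip\noindent{\bf Step 1. Positioning the tori.}
Let $\mathcal A$ consist of disjoint meridional annuli that cut copies of the $X_i$ off $X$. Isotope first the thin levels and then the thick levels to meet $\mathcal A$ in essential curves, as few as possible. This is possible by incompressibility and strong irreducibility (see \cite{Schultens} and \cite[Section 4]{KRsmall}). No dipping annulus is then boundary parallel. So each non-trivial compression body has a meridian disk that misses $\mathcal A$: boundary compress a dipping annulus if there is one, and otherwise use Lemma~\ref{lem:annuli}(1). Close up each annulus of $\mathcal A$ near $\del X$ to form $T_i$. The levels meet $T$ in meridians, and strong irreducibility gives:
\begin{itemize}
\item[$(*)$] A component of $H_j\cap X_i$ contains the boundary of a meridian disk of $C_j^-$ if and only if it contains the boundary of a meridian disk of $C_j^+$.
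\end{itemize}

We now apply two moves for as long as possible. If $T$ meets a compression body in an annulus with both ends on the negative boundary, push an innermost such annulus across the thin level. If a level meets $X_i$ in a surface with an annulus or torus component, shrink $X_i$ by removing the region of parallelism given by Corollary~\ref{cor:simple}. The moves preserve $(*)$. Each lowers the number of curves in which $T$ meets the levels, or keeps that number and lowers the number of tori in the $X_i$. So the process ends, and we call the final position {\it tidy}.

In tidy position $T$ meets the compression bodies in spanning and dipping annuli, and Lemma~\ref{lem:annuli} applies. (A torus $T_i$ that misses all levels is parallel in $Y$ to a thin torus. We discard the product between them, and count $T_i$ as part of the negative boundary of the compression body containing it.) The thin levels meet $Y$ in annuli and tori, being incompressible with boundary made of fibers. Every piece has $\Delta(Z)\ge0$. If $\Delta(Z)=0$, then $Z$ is either $R_Z\times[0,1]$ or a solid torus with $R_Z=\emptyset$. The second possibility does not occur in any $X_i$, by tidiness. Consequently,
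\begin{equation}\label{eq:sinks}
a(Z)\le\Delta(Z)\quad\text{for every piece }Z\subset X_i.
\end{equation}

Let $\kappa_i=\sum_j\|H_j\cap X_i\|-\sum_j\|F_j\cap X_i\|$, and define $\kappa_Y$ likewise. Then $\kappa_i$ is the sum of $\Delta(Z)$ over the pieces in $X_i\cap\bigcup C_j^-$, and also over the pieces in $X_i\cap\bigcup C_j^+$. The same holds for $Y$. Hence $\kappa_Y\ge0$ and $\kappa_i\ge\|H_j\cap X_i\|$ for all $j$. If $\kappa_i=\|H_j\cap X_i\|$, then
\begin{equation}\label{eq:products}
\begin{gathered}
\Delta(Z)=0\text{ for all pieces }Z\subset X_i\\
\text{in }C_k^+\text{ with }k<j\text{, or in }C_k^-\text{ with }k>j.
\end{gathered}
\end{equation}

\begin{clm}\label{clm:cost}
$\kappa_i\ge2b_i-2$. If equality holds, then some $H_j\cap X_i$ is connected and contains the surface $\s$ of $X_i$.
\end{clm}

\begin{proof}
Suppose that $\kappa_i\le2b_i-2$. We sweep out $X_i$ from the bottom up, one piece at a time. In a piece $Z\subset C_j^-$ we start from $R_Z$ or from a point, add the 1-handles of Lemma~\ref{lem:annuli}(1), and then push the surface through the dipping annuli to reach $Q_Z$. If $Q_Z$ has a compressing disk in $Z$, we first sweep out $Z$ cut along that disk in this way, and add the dual 1-handle last. Pieces in $C_j^+$ are swept in the reverse manner. (If $T_i\subset R_Z$, we sweep its collar by a growing boundary parallel annulus.)

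While $Z$ is being swept, the part $S_Z$ of the surface in $Z$ satisfies $\|S_Z\|\le\|Q_Z\|$. When $Q_Z$ compresses in $Z$, this inequality is strict unless $S_Z$ is parallel to $Q_Z$. By tidiness at most four components have $\chi\ge0$ at any time: one growing from a point, one coming from $T_i$, and two created by the compression. Theorem~\ref{thm:barrier} now gives a component $S$ that contains $\s$. In particular $\kappa_i=\|S\|=2b_i-2$.

The surface $S$ is compressible, so it is not part of a thin level. If it is parallel to a component of some $H_j\cap X_i$, we are done, because every other component would have $\chi<0$. Otherwise $S$ lies in the piece $Z$ being swept, $Q_Z=H_j\cap X_i$, and $Q_Z$ is incompressible in $Z$. By $(*)$ it is incompressible on both sides. Therefore $Z$ is $\pi_1$-injective in $X_i$. So is the region that $S_Z$ cuts off from $Z$ on the side away from $Q_Z$, since up to homotopy $Z$ is obtained from it by adding points and arcs.

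A $V$-curve and a $W$-curve on $S$ are thus null-homotopic on the same side of $S$, say the side containing $V\cap X^\circ$. But $V\cap X^\circ$ is cut off from that side by incompressible annuli. So the $W$-curve is also a $V$-curve, contrary to Proposition~\ref{pro:knots}(3).
\end{proof}

Call $i$ {\it tame} if $\kappa_i=2b_i-2$, and {\it wild} otherwise. By \eqref{eq:net},
$$e=\kappa_Y+\sum_i(\kappa_i-(2b_i-2)).$$
So $e\ge0$, and at most $e$ indices are wild.

Let $i$ be tame and let $j$ be as in Claim~\ref{clm:cost}. By \eqref{eq:products}, for $k\ne j$ the surface $H_k\cap X_i$ is an essential subsurface of a parallel copy of a thin level. So all levels other than $H_j$ meet $X_i$ in $\pi_1$-injective surfaces. Choose a copy $X_i^\circ\subset X_i$ that meets $H_j$ in $\s^\circ$, and remove the trivial curves in which its boundary meets the other levels. Between $\del X_i^\circ$ and $T_i$ the levels consist of annuli and tori. So we may replace $X_i$ by $X_i^\circ$ without changing $\kappa_i$.

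Do this for all tame $i$, and then make the position tidy again. At a tame index the moves only carry annuli into or out of $X_i$, away from $H_j$, by Lemma~\ref{lem:push}(1). We keep the same sets of tame and wild indices. For tame $i$ we now have $H_j\cap X_i=\s$, and \eqref{eq:products} holds. Also
\begin{equation}\label{eq:wild}
\kappa_Y+\sum_{i\text{ wild}}\kappa_i=e+\sum_{i\text{ wild}}(2b_i-2)\le2be.
\end{equation}

\smallskip\noindent{\bf Step 2. A first diagram.}
Take a copy of $P$ in $Y$ transverse to the levels. Its $p$ holes are the vertices, and the arcs in which it meets the levels are the edges. The corners correspond to the annuli into which the levels cut $T$, and we identify the two. A corner is {\it black} if it lies in some $C_j^-$, and {\it white} otherwise. Each face lies in a single piece in $Y$.

Number the dipping annuli in each $C_j^\pm$ as in Lemma~\ref{lem:annuli}. Label $A_k$ a source if $D_k\subset Y$, and a sink otherwise. Each annulus in which a thin level meets $Y$ has two boundary circles, and each circle adjoins one black and one white spanning corner. At one circle, label the black corner a source and the white corner a sink. At the other circle do the opposite.

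We order the corners by {\it height}, following the order $C_1^-,C_1^+,C_2^-,\dots$. Within $C_j^-$ the spanning sources are lowest, then come $A_1,\dots,A_r$, and then the spanning sinks. Within $C_j^+$ this order is reversed. The word {\it deeper} means lower for black corners and higher for white corners.

Call a face regular if its piece has $\Delta=0$. By Lemma~\ref{lem:annuli}(3), a piece $Z\subset Y$ adjoins at most $1+\Delta(Z)/2$ sources. So the irregular faces contain at most $2\kappa_Y$ sources. Moreover:
\begin{itemize}
\item[$(**)$] A source in a regular face is deeper than all other corners of that face.
\end{itemize}
Indeed, it is the only source of its piece, so this is clear if it is spanning. If it is a dipping annulus $A_k$, then the piece is a solid torus with meridian disk $D_k$. This disk meets all the other annuli of the piece, so they have larger indices.

\smallskip\noindent{\bf Step 3. The ports of a tame summand.}
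Let $i$ be tame, with $H_j\cap X_i=\s$. We describe the side of $\s$ below $H_j$, which we may call $V$. The other side is symmetric, with colors exchanged and heights reversed. Along a port of $V$ the dipping corners alternate in color, beginning and ending with black. The white ones are all sources, by \eqref{eq:sinks} and \eqref{eq:products}. In the next claim and its proof, all corners are dipping.

\begin{clm}\label{clm:ports}
Let $y$ be a source of $\omega_i$ whose port lies in $V$, and let $x=\delta(y)$. Then the port $y$ contains a black source. The port $x$ contains either a black source, or a black corner lower than some black source in the port $y$.
\end{clm}

\begin{proof}
Up to homotopy, $V$ is built through spaces $\emptyset=U_0\subset U_1\subset\dots\subset U_u=V$, by steps of four types, in which its corners appear in order of height:
\begin{enumerate}
\item[(a)] add a point or an arc;
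\item[(b)] add a disjoint circle, the core of a black sink;
\item[(c)] add nothing, but record a black source, whose core is already present;
\item[(d)] attach a white corner along its two boundary circles.
\end{enumerate}
To see this for a piece in $C_k^-$, cut it along its disks $D_l$, build the result using (a), and reglue along the disks in increasing order. A piece in $C_k^+$ is a product by \eqref{eq:products}, so adding it amounts to attaching its white corners. Each component of each $U_k$ is $\pi_1$-injective in $V$. In (d), each boundary circle is homotopic, before the step, to the core of an earlier black corner of the same port.

We first prove the following statement.
\begin{itemize}
\item[$(\dagger)$] Let $w$ be an unoriented loop in $U_k$ that is freely homotopic in $V$ to the core of a port $B$. Then either $w$ is homotopic in $U_k$ to a corner of $B$ that has appeared by step $k$, or a black source of $B$ appears after step $k$.
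\end{itemize}
Suppose the first alternative fails. Consider the first step after which $w$ is homotopic to a corner of $B$ that has appeared. It is not of type (a) or (b). Suppose it is of type (d). Then $w$ becomes homotopic to an earlier corner. By the conjugacy theorem for amalgams and HNN extensions, $w$ was already homotopic to a power of a boundary circle of the new annulus. The cores of the ports form a basis of $H_1(V)$, so this annulus lies in $B$ and the exponent is $\pm1$. This contradicts the choice of the step. So the step is of type (c), proving $(\dagger)$.

Let $G=\langle x,g_y\rangle$, and write $y=r(x,g_y)$. Take the least $k$ such that a conjugate of $G$ lies in the group of a component of $U_k$. Step $k$ attaches an arc or an annulus, and $G$ acts on the corresponding Bass--Serre tree without a fixed vertex. Each edge stabilizer in $G$ is trivial, or is the intersection of $G$ with a conjugate of the cyclic group of a port. By homology, this intersection is trivial unless the port is $x$ or $y$. As $G$ is a free factor of $\pi_1(V)$, it is malnormal. So a non-trivial edge stabilizer is conjugate in $G$ to $\langle x\rangle$ or $\langle y\rangle$.

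By Lemma~\ref{lem:rigid}, $y$ fixes no vertex. The corners that have appeared by step $k$ can all be homotoped into $U_{k-1}$, so $y$ is homotopic in $U_k$ to none of them. By $(\dagger)$, the port $y$ has a black source that appears after step $k$. Applying $(\dagger)$ to $x$ gives the second assertion.
\end{proof}

\smallskip\noindent{\bf Step 4. Simplifying the diagram.}
Let $u,z,u'$ be consecutive corners of a vertex, where $u$ is a source and $u'$ is deeper than $u$. Join the two ends of edges on either side of $z$, and pull the resulting arc off the vertex. (If it closes up, erase it.) The three corners merge into one, which inherits the name, label and height of $u'$. We call this {\it cancelling} $u$ and $z$.

The face of $z$ simply loses a corner. If $u$ and $u'$ were in different faces, these merge, and we call the new face regular when both were regular. If they were in the same face, that face was irregular by $(**)$, and we call what remains of it irregular. Property $(**)$ persists because $u'$ is deeper than $u$. The number of sources in irregular faces does not grow. Indeed, a source can enter an irregular face only from a regular face containing $u'$, and then the deleted source $u$ was in an irregular face.

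First we remove the spanning corners. They come in adjacent pairs, a source $u$ and a sink $z$, one pair for each circle where $T$ meets a thin level. If $u$ is black, then in moving from $u$ through $z$ we descend until we reach a black dipping corner. Hence the next remaining corner $u'$ is lower than $u$. The white case is symmetric. So all these pairs can be cancelled.

Next we keep just one corner in each port of each tame vertex. We again describe the ports below $H_j$. In the port of a source of $\omega_i$, keep the highest black source. In the port of a sink of $\omega_i$, keep a black source if there is one, and otherwise the lowest black corner. Cancel the other corners in pairs, working inward from the two ends of the port. At each stage $z$ is the black corner at the end, $u$ is the white source next to it, and $u'$ is a white corner in the adjacent port. The corner $u'$ is above $H_j$ and $u$ is below, so the cancellation is allowed.

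Finally, wherever the corner kept in the port of a sink is a source, relabel it as a sink. Conclusion (2) now holds. Conclusions (1) and (3) follow from \eqref{eq:sinks}, \eqref{eq:wild} and Step~2. By Claim~\ref{clm:ports}, before the relabeling the corner kept for $\delta(y)$ was either a source or deeper than the corner kept for $y$. So (4) follows from $(**)$. This proves Theorem~\ref{thm:planar}.
\end{proof}

\section{Wang tiles and upper bounds}\label{sec:upper}

Let $\T$ be a set of $m\ge1$ Wang tiles. We write a tile as the list $\tau=(\tau_E,\tau_N,\tau_W,\tau_S)$ of its east, north, west and south colors. The summands of $nK$ occur in fixed proportions, while the proportions in a tiling are unknown. We therefore add tiles that can absorb the unused ones. With new colors $a_1,\dots,a_6$, put
\begin{gather*}
\tau^h=(\tau_W,a_1,\tau_E,a_2),\qquad\tau^v=(a_3,\tau_S,a_4,\tau_N),\\
z=(a_4,a_2,a_3,a_1),\quad z^h=(a_5,a_2,a_5,a_1),\quad z^v=(a_4,a_6,a_3,a_6).
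\end{gather*}
Let $\T^+$ be the union of $\T$ and these tiles. The {\it inventory} is the list made of $\tau,\tau^h,\tau^v$ for every $\tau\in\T$, of $m-1$ copies of $z$, and of one copy each of $z^h$ and $z^v$. In the inventory each color occurs as often on the east as on the west, and as often on the north as on the south.

\begin{lem}\label{lem:garbage}
Consider a tiling of the plane by $\T^+$ with a tile of $\T$ at the origin. Then either all its tiles are in $\T$, or the tile at $(1,1)$ is $z$.
\end{lem}

\begin{proof}
A tile $z^h$ fills its row, and the adjacent rows consist of tiles $\tau^h$. The next rows can contain only $z$ and $z^h$, hence only $z^h$, and so on. This leaves no room for a tile of $\T$. So $z^h$ does not occur, and similarly $z^v$ does not. Then tiles $z$ alternate with tiles $\tau^h$ in any column containing either, and with tiles $\tau^v$ in any row containing either. If any of these tiles occurs, they fill three cosets of $2\Z^2$. The origin lies in the fourth, which is diagonally opposite to the coset of $z$.
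\end{proof}

We view $\Z^2$ as the set of centers of a tiling by hexagons. The sides of a hexagon are numbered counterclockwise by $d\in\Z/6$. Sides $0,1,2$ face the directions $(1,0),(1,1),(0,1)$, and side $d+3$ is opposite to side $d$. Code the east--west colors and the north--south colors by even integers at least $8$, all different. For a tile of $\T^+$ let $\lambda_0,\lambda_2,\lambda_3,\lambda_5$ be the codes of its east, north, west and south colors, and let $\lambda_1=\lambda_4=6$. Put $s(\lambda)=0^41^\lambda0^4$ and $\bar s(\lambda)=1^40^\lambda1^4$, and
\begin{align*}
u_0&=1^4s(\lambda_0)1^6,&u_1&=1^6s(\lambda_1)1^6,&u_2&=1^6s(\lambda_2)1^4,\\
u_3&=0^6\bar s(\lambda_3)0^4,&u_4&=0^6\bar s(\lambda_4)0^6,&u_5&=0^4\bar s(\lambda_5)0^6.
\end{align*}
The word of the tile is
$$\omega=u_0\,1\,u_1\,1\,u_2\,0\,u_3\,0\,u_4\,0\,u_5\,0.$$
We write $u_d$ along side $d$, and the six single letters at the vertices of the hexagon. When two colors match, the corresponding words $u_d$ and $u_{d+3}$ are obtained from each other by reversing and exchanging $0$ with $1$.

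A {\it run} is a maximal string of equal letters. The runs of $\omega$ are six {\it coded} runs of lengths $\lambda_d$, some runs of length $4$, and six {\it odd} runs
$$1^{13},\quad1^{13},\quad0^7,\quad0^{11},\quad0^{11},\quad0^7,$$
one at each vertex of the hexagon.

We mark $\omega$ as follows. For the second letter $y$ of a run of sources, $\delta(y)$ is the sink just before the run. For the next to last letter, $\delta(y)$ is the sink just after the run. All other sources are called {\it ordinary}. The third and fourth letters of the coded run of $u_3$ are the {\it base sinks}, and $\delta$ sends an ordinary source to the base sink of its parity.

Let $K$ be the connected sum of the knots $K_\omega$ over the inventory. Let $c$ be the sum of $|\omega|/2-1$ over the inventory, where $|\omega|$ is the length, and let $2b$ be the greatest length.

\begin{pro}\label{pro:upper}
Let $\omega_1,\dots,\omega_p$, of lengths $2b_i$, be the words of the tiles in a tiled rectangle with sides at most $2N$. Then
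$$t(\#_{i=1}^pK_{\omega_i})\le\sum_{i=1}^p(b_i-1)+16bN.$$
\end{pro}

\begin{proof}
Put a vertex in each hexagon, with corners reading its word. Join adjacent vertices by parallel edges, so that facing letters on a common side share a face with two corners. Where three hexagons of the rectangle meet we get a face with three corners. Call these faces {\it inner}. Each contains exactly one source. Join the remaining ends of edges in consecutive pairs around the outside. The graph is connected. At most $16bN$ corners lie in non-inner faces, since they belong to tiles on the border.

Use the decomposition $X=Y\cup\bigcup X_i$ of Section~\ref{sec:planar}, with $\del X$ placed in a non-inner face. The surfaces $\s\subset X_i$ and the annuli $(\text{edge})\times S^1$ form a closed connected surface of genus $1+\sum(b_i-1)$. For each corner of a non-inner face, add a tube along an essential arc of the corresponding port. Call the result $H$. It suffices to show that $H$ is a Heegaard surface.

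Fill $\del X$ with a solid torus, extending the product structure of $Y$. Each side of $H$ is then connected. It is made of one handlebody from each $X_i$, solid tori over faces, and 1-handles. These are glued along disks and along the ports of inner faces. Hence each side is irreducible.

In the van Kampen presentation of a side, use the source of each inner face to eliminate the generator of its solid torus. There remains one relation for each sink $x$ of an inner face. If $y$ is the source of that face, the relation equates $x$ with a conjugate of $r(\delta(y),g_y)^{\pm1}$ by stable letters.

The partial map $x\mapsto\delta(y)$ has no cycles. Indeed, its values are base sinks or sinks adjacent to a source. A sink adjacent to a source shares its inner face with the end of a run of sources or with the middle of a run $1^{13}$. Both are ordinary, so this sink is sent to a base sink. A base sink faces an ordinary source of the next tile to the west, so it is sent to a base sink of that tile.

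Thus the relations can be used one after another to eliminate the generators $x$. The group is free, and each side is a handlebody. The solid torus containing the filling is attached along disks only, so removing the filling leaves a compression body.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiles}(1)]
Suppose that $\T$ tiles an $N\times N$ square, using $n_\tau$ copies of $\tau$. We arrange $N^2$ copies of the inventory into tiled rectangles. The first is this square. For the second, replace each $\tau$ in the square by $\tau^h$, reverse each row, and insert a row of tiles $z^h$ above each row. The third is made in the same way from the columns, using $\tau^v$ and $z^v$.

For each $\tau$ there remain $N^2-n_\tau$ copies of each of $\tau,\tau^h,\tau^v$. There are also $(m-1)N^2=\sum_\tau(N^2-n_\tau)$ copies of $z$. These form blocks
$\left(\begin{smallmatrix}\tau^v&z\\ \tau&\tau^h\end{smallmatrix}\right)$,
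each of which matches itself on all sides. The blocks for one $\tau$ fill at most two rectangles with sides at most $2N$. We have used at most $2m+3$ rectangles. Proposition~\ref{pro:upper} and the subadditivity of $t+1$ give the result, with $L=(2m+3)(16b+1)$.
\end{proof}

\section{Undecidability of the growth rate}\label{sec:proof}

We keep the notation of Section~\ref{sec:upper}. Apply Theorem~\ref{thm:planar} to $nK$. It gives $e=2(t(nK)-cn)\ge0$ and a diagram, from which we discard any isolated (hence wild) vertices. We write $O(e)$ for a quantity bounded by $e$ times a constant depending only on $\T$.

A face is {\it plain} if it consists of one source and one sink. We then call these two corners plain, and say that they are {\it paired}. Consecutive plain corners of a vertex are paired with consecutive corners of a single vertex, in reverse order. A {\it zone} of a tame vertex is an odd run together with its two neighboring letters. The six zones are disjoint. Between consecutive zones lies one coded run, together with its two neighboring letters.

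\begin{dfn}
A tame vertex is {\it perfect} if it has exactly six non-plain corners, one in each zone, each of these lies in a face with three corners, and all its other corners are paired with corners of tame vertices.
\end{dfn}

\begin{lem}\label{lem:perfect}
All but $O(e)$ vertices are perfect.
\end{lem}

\begin{proof}
Let the diagram have $k$ components, $p$ vertices, $f$ faces, $n_0$ sinks and $n_1$ sources. Let $f_0$ be the number of faces without a source. There are $(n_0+n_1)/2$ edges, so Euler's formula gives
$$f-n_1=2k+(n_0-n_1-2p)/2.$$
In the word of a tile, the sinks outnumber the sources by $2+\lambda_3+\lambda_5-\lambda_0-\lambda_2$. The average of this number over the inventory is $2$. By Theorem~\ref{thm:planar}(1) and (2), $n_0-n_1-2p\le O(e)$. By (3) and (4), $n_1\le f-f_0+O(e)$. Hence
\begin{equation}\label{eq:empty}
f_0\le2k+O(e).
\end{equation}

Let $\deg(v)$ be the number of non-plain corners at $v$, and $|\Phi|$ the number of corners of a face $\Phi$. Euler's formula can also be written as
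\begin{equation}\label{eq:gb}
\sum_v(\deg(v)-6)+\sum_{\Phi\text{ not plain}}(2|\Phi|-6)=-12k.
\end{equation}
We estimate the negative terms.

No odd run of sources has the length of a run of sinks. So a zone whose corners are all plain is paired with corners of a wild vertex, and these include a sink. There are thus $O(e)$ such zones, and $O(e)$ vertices with $\deg(v)<6$.

A non-plain face with $|\Phi|\le2$ has no source, or consists of two sources, or consists of a single source. Faces of the second kind are irregular, so there are $O(e)$ of them. A face of the third kind is bounded by a loop, so the two corners on either side of its source lie in a common face. At a tame vertex, our choice of $\delta$ makes these corners either two sources, or a source $y$ and $\delta(y)$. In both cases one of them is a source in an irregular face. At a wild vertex with more than two corners, the same is true unless one of them is a sink. So there are $O(e)$ faces of the third kind too.

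Let $\Pi$ be the sum of the positive terms in \eqref{eq:gb}. By \eqref{eq:empty},
$$12k+\Pi\le4f_0+O(e)\le8k+O(e).$$
Therefore $k$, $\Pi$ and $f_0$ are all $O(e)$. It follows that $O(e)$ vertices have $\deg(v)>6$, and that the non-plain faces with $|\Phi|\ne3$ have $O(e)$ corners in total. Finally, if a tame vertex has just one non-plain corner in each zone and no others, then each of its six strings of plain corners includes a source. So only $O(e)$ of these strings are paired with wild vertices.
\end{proof}

At a perfect vertex $v$ the edges form six parallel families, one for each side $d$. Let $\nu_d(v)$ be the vertex at the other end of family $d$. The coded run on side $d$ of $v$ is paired with a run of the same length in the other letter. This can only be the coded run on side $d+3$ of $\nu_d(v)$. So the colors match, and $\nu_d$ is injective. The non-plain faces at $v$ are triangles. Hence, whenever the vertices involved are perfect,
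$$\nu_{d+3}\nu_d=\mathrm{id}\quad\text{and}\quad\nu_{d+2}\nu_d=\nu_{d+1}.$$
In particular $\nu_0\nu_2=\nu_1=\nu_2\nu_0$.

Call $v$ {\it $\rho$-perfect} if all vertices reached from it by at most $\rho$ of the maps $\nu_d$ are perfect. By Lemma~\ref{lem:perfect}, at most $C_\rho e$ vertices are not $\rho$-perfect, where $C_\rho$ depends only on $\rho$ and $\T$. If $v$ is $(2\rho+2)$-perfect, then placing the tile of $\nu_0^i\nu_2^j(v)$ at $(i,j)$ gives a tiling of $[-\rho,\rho]^2$ by $\T^+$. We call it the tiling {\it seen from $v$}.

Call a perfect vertex $v$ {\it exceptional} if its tile is in $\T$ and the tile of $\nu_1(v)$ is not $z$. Among the summands of $nK$ there are $mn$ tiles of $\T$ and only $(m-1)n$ tiles $z$. Hence
\begin{equation}\label{eq:exceptional}
\text{at least }n-O(e)\text{ vertices are exceptional.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tiles}(2)]
Suppose that $\T$ does not tile the plane. By Lemma~\ref{lem:garbage} and compactness, there is $\rho\ge1$ such that every tiling of $[-\rho,\rho]^2$ by $\T^+$ with a tile of $\T$ at the origin has $z$ at $(1,1)$. So no exceptional vertex is $(2\rho+2)$-perfect. By \eqref{eq:exceptional}, $n=O(e)$, as required.
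\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiles}(3)]
Suppose that $e$ stays bounded for an infinite set of $n$. Below, ``bounded'' means bounded on this set. We will find a tiling of the plane by $\T$ with a non-zero period.

Let $\Gamma$ be the planar graph on the perfect vertices, with one edge for each family joining two of them. Summing the directions of the sides crossed assigns a {\it displacement} in $\Z^2$ to each path in $\Gamma$. A face of $\Gamma$ with a corner at a $1$-perfect vertex is a triangle of displacement zero. The other faces have bounded total length. A simple closed path encloses a union of faces of its component, so its displacement is bounded.

Call a maximal path in direction $\pm(1,0)$ a {\it row}, and one in direction $\pm(0,1)$ a {\it column}. A closed row or column has non-zero displacement equal in size to its length, so its length is bounded. The other rows and columns end at vertices that are not $1$-perfect, so their number is bounded. Take one such row and one such column. Two common vertices that are consecutive along the column determine a simple closed path, made of a segment of each. It has displacement $(i,j)\ne0$ and length $|i|+|j|$, which is therefore bounded. Thus all but boundedly many vertices of $\Gamma$ lie on a closed path with bounded length and non-zero displacement.

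By \eqref{eq:exceptional}, for any $\rho$ and all large $n$ in our set, some such vertex is exceptional and $\rho$-perfect. Let $\rho\to\infty$, and pass to a subsequence along which the displacement is constant and the tilings seen from these vertices converge. The limit is a tiling of the plane by $\T^+$ that is invariant under this displacement. By Lemma~\ref{lem:garbage} all its tiles are in $\T$. So $\T$ is not aperiodic. This proves (3), and with it Theorem~\ref{thm:tiles}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aperiodic}]
Apply Theorem~\ref{thm:tiles} to an aperiodic set. Writing $n$ as a sum of at most four squares, we get $t(nK)\le cn+4L\sqrt n$ from (1) and subadditivity. By (3), $t(nK)-cn\to\infty$. A sequence with eventually periodic differences stays within a bounded distance of a linear function, and this one does not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
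Suppose that such an algorithm exists. Given $\T$, compute $K$, $c$ and $L$, and check by exhaustion whether $\T$ tiles a square of side $N=L+1$. If it does not, then it does not tile the plane. If it does, then \eqref{eq:fekete} and Theorem~\ref{thm:tiles} give
$$c\le\gr(K)+t(K)\le c+L/N<c+1.$$
So $\gr(K)$ is an integer exactly when $\gr(K)+t(K)=c$. By Theorem~\ref{thm:tiles}(1) and (2), this happens exactly when $\T$ tiles the plane. We could therefore decide whether $\T$ tiles the plane, contrary to Berger's theorem.
\end{proof}

\end{document}
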